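\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ext}{ext}
\def\<{\langle}
\def\>{\rangle}
\def\proof{\noindent{\it Proof: }}
\def\qed{\unskip\nobreak\hskip5pt\hbox{\vrule width4pt height6pt depth1.5pt}\par\medskip}

\begin{document}
\title{Analytic spheres whose rotational symmetry is only intrinsic.}
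\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\small Moutinho and Tojeiro proved that every
connected group of isometries of a compact Euclidean hypersurface of
dimension $n\geq 3$ is induced by rigid motions. We settle the case $n=2$ in
the negative, even for real analytic embeddings. We construct analytic spheres
in $\R^3$ whose metrics admit a circle of isometries, only finitely many of
which are induced by rigid motions. Consequently, there exist flexible closed
analytic surfaces, so Euler's rigidity conjecture fails in the analytic class.
The examples can be taken arbitrarily close to a convex surface, and there are
also examples in the three-sphere and in hyperbolic space. This determines, for
each space form, the exact range of dimensions in which the theorem holds.}

\section{Introduction}

Let $f\colon M^n\to\Q_c^{n+1}$ be an isometric immersion of a compact connected
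Riemannian manifold into the simply connected space form of curvature $c$. We
call $f$ {\em equivariant\/} if, for each $\gamma$ in the identity component
$Iso^0(M^n)$ of the isometry group, $f\circ\gamma$ is congruent to $f$, that
is, equal to $f$ followed by an isometry of $\Q_c^{n+1}$. By the main theorem
of Moutinho and Tojeiro \cite{mt}, this is always so if $c=0$ and $n\geq3$.
Their proof comes from Sacksteder's work \cite{sa} on rigidity and does not
apply to surfaces. On the other hand, a compact surface in $\R^3$ with
curvature $K\geq0$ is convex, hence rigid \cite{po}, hence equivariant. One
would thus like the theorem to hold for all $n\geq2$, at least for analytic
embeddings. We show that it does not. Denote by $R_\vartheta$ the rotation of
$\Sf^2$ through the angle $\vartheta$ about the vertical axis.

\begin{theorem}\label{thm:main} For every $c\in\R$ there exist a real analytic
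metric on $\Sf^2$ invariant under all $R_\vartheta$, a real analytic isometric
embedding $f\colon\Sf^2\to\Q_c^3$ of that metric, and an integer $m\geq2$, such
that $f\circ R_\vartheta$ is congruent to $f$ if and only if
$\vartheta\in(2\pi/m)\Z$. For $c=0$, there is a sequence of such embeddings
that converges in the $C^\infty$ topology to an embedding onto a convex
rotation surface.
\end{theorem}

By the last assertion, the sufficient condition $K\geq0$ cannot be relaxed to
$K\cdot\mbox{Area}>-\delta$ for any $\delta>0$.

Recall that a {\em flex\/} of a surface is a family of immersions with the same
induced metric that is continuous in the $C^2$ topology. It is {\em trivial\/}
if all its members are congruent. Euler's rigidity conjecture asserts that
closed surfaces in $\R^3$ have only trivial flexes (see \cite{ya}, Problem 50,
and \cite{ars}, Definition 1.1 and Problem 1.2). The family
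$f\circ R_\vartheta$ yields at once:

\begin{corollary}\label{cor:flex} There exists an embedded real analytic sphere
in $\R^3$ with a nontrivial flex through embeddings, real analytic jointly in
the point and the parameter. The same holds in every $\Q_c^3$.
\end{corollary}

Cohn-Vossen \cite{cv} and Rembs \cite{re} found closed rotation surfaces with
nontrivial infinitesimal bendings, and Connelly \cite{co} found flexible
polyhedra. Nonrigid smooth tight surfaces were recently constructed in
\cite{gqrz}. The closest result to Corollary \ref{cor:flex} is a preprint of Hu
\cite{hu}, which announces a flexible embedded sphere of class $C^\infty$. That
sphere contains open planar pieces, so it is not analytic. We know \cite{hu}
only through the account in \cite{ars}, according to which it uses
Schr\"odinger operators for the Fourier modes and the angle swept by the
characteristics, as we do. We claim no priority in the $C^\infty$ class. To our
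knowledge, no analytic example was known.

In the opposite direction, Alencar, Rosenberg and Silva Neto \cite{ars} proved
the local rigidity of nonconvex rotation spheres that satisfy a spectral gap
condition. Sabitov \cite{sab} proved Euler's conjecture for rotation surfaces
of genus zero in the class of {\em sliding\/} bendings, those that move a
surface along itself, analytic in the parameter. The flex in Corollary
\ref{cor:flex} is a sliding bending: the distances in space between points of
the surface change, but the image does not. We do not decide whether a closed
analytic surface can flex through noncongruent images.

Theorem \ref{thm:main} completes the picture of \cite{mt} as follows.

\begin{corollary}\label{cor:range} Let $n\geq2$. All compact hypersurfaces
$f\colon M^n\to\Q_c^{n+1}$ are equivariant if and only if either $n\geq4$, or
$n=3$ and $c\leq0$.
\end{corollary}

It also shows that $n\geq3$ is needed in the results on polar actions and on
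warped products, Theorems 2 and 6 of \cite{mt}.

\begin{corollary}\label{cor:warp} There exists a compact analytic surface in
$\R^3$ that carries an isometric action of $SO(2)$ of cohomogeneity one, and
has an open dense subset isometric to a warped product of an interval and a
circle, but is not a rotation surface.
\end{corollary}

We obtain $f$ by bifurcation from an infinitesimally flexible rotation surface,
letting the metric vary among rotationally invariant ones. The scheme is that
of Crandall and Rabinowitz \cite{cr}, but the equation changes type and has
small divisors. We therefore solve simultaneously for coordinates in which the
asymptotic curves do not move, and use the Nash--Moser theorem in Hamilton's
form \cite{ha}. Straightening the characteristics is an idea familiar from
water waves \cite{pt}, and the use of badly approximable numbers to get a
bounded inverse is familiar from nonlinear wave equations \cite{ba}. The mode
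equation (\ref{eq:ode}) below is a form of Cohn-Vossen's, and the modes of our
model operator are P\"oschl--Teller operators, which also appear in \cite{ars}.

\section{The Darboux equation}

Let $x\in[-1,1]$ be the height and $\theta$ the longitude on $\Sf^2$. We set
$x=\tanh t$, and a prime stands for $\partial_t=(1-x^2)\partial_x$. Let $G$ be
the group generated by the $R_\vartheta$ and the reflections
$\theta\mapsto-\theta$ and $x\mapsto-x$. A tensor field $u$ has
{\em frequency\/} $n$ if $R_\vartheta^*u=e^{in\vartheta}u$. Unless otherwise
stated, metric notions refer to the round metric, whose area element is
$dx\,d\theta$. We write $\|\cdot\|_s$ for the norm of the Sobolev space $H^s$,
$|\cdot|_s$ for the $C^s$ norm, and $\lesssim$ for an inequality up to a
constant factor.

Given $\beta\in\R$, put
$$q=1-\beta(1-x^2),\qquad \Theta=\partial_\theta\otimes\partial_\theta,\qquad
A=\frac{\partial_t\otimes\partial_t+q\,\Theta}{1-x^2}.$$
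Thus $A$ is the inverse of the round metric minus $\beta\Theta$. It is smooth
and nowhere zero on $\Sf^2$. For a symmetric contravariant $2$-tensor $T$, let
$T^\perp$ be its component pointwise orthogonal to $A$. Our model operator is
$$Pv=\dv(A\,dv)=\Delta v-\beta v_{\theta\theta}.$$

Near a point of $\Q_c^3$ we use the projective model, with the metric $g_c$ and
the function $\rho_c$ given at $p\in\R^3$ by
$$g_c=\frac{|dp|^2}{1+c|p|^2}-\frac{c\<p,dp\>^2}{(1+c|p|^2)^2},\qquad
\rho_c=\frac{1-(1+c|p|^2)^{-1/2}}{c},\qquad \rho_0=\frac{|p|^2}2.$$
Both are analytic in $(c,p)$. With respect to $g_c$ one has
$\hess\rho_c=(1-c\rho_c)g_c$ and $|\nabla\rho_c|^2=2\rho_c-c\rho_c^2$.

Now let $g$ be any metric on $\Sf^2$, with curvature $K$, and let $\rho$ be a
function. Taking gradient and Hessian with respect to $g$, define
$$H=(1-c\rho)I-\hess\rho,\qquad C=(\tr H)I-H,\qquad
\mu=(2\rho-c\rho^2-|\nabla\rho|^2)^{1/2}.$$
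We only consider pairs with $\mu>0$, and set
$$\cD(g,\rho)=\mu^{-3}\det H-(K-c)\mu^{-1}.$$
We also regard $C$ as a contravariant tensor by means of $g$. Its matrix in any
chart is then the adjugate of $(H_{ij})$ divided by $\det(g_{ij})$. Let
$J\,dx\,d\theta$ be the area element of $g$. If $\<C,A\>>0$, then a function
$a>0$ and a tensor $E=E^\perp$ are determined by
\begin{equation}\label{eq:E} J\mu^{-3}C=a^2(A+E).\end{equation}
The first two parts of the next lemma are classical.

\begin{lemma}\label{le:darboux}
$(i)$ If an immersion $f$ of $\Sf^2$ into the model is transversal to the
position vector, then $g=f^*g_c$ and $\rho=\rho_c\circ f$ satisfy $\cD=0$, and
$H/\mu$ is the shape operator of $f$ for the inner normal.

\noindent$(ii)$ If $\cD(g,\rho)=0$, then $(\Sf^2,g)$ has an isometric immersion
into $\Q_c^3$ with shape operator $H/\mu$.

\noindent$(iii)$ For any pair with $\<C,A\>>0$ there is a function $V$ such that
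\begin{equation}\label{eq:lin}
D_\rho\cD\,(u/a)=-J^{-1}a\,\big(Pu+\dv(E\,du)-Vu\big)
\end{equation}
for all $u$. The quantities $\cD,J,a,E,V$ depend analytically on $c$ and on a
finite jet of $(g,\rho)$, and their formation commutes with $G$.
\end{lemma}

\proof In $(i)$, the normal component of the gradient of $\rho_c$ has length
$\mu$. Restricting $\hess\rho_c$ to the surface shows that $H/\mu$ is the shape
operator, and $\cD=0$ is the Gauss equation.

For an arbitrary pair we have $\mu\nabla\mu=H\nabla\rho$ and $CH=(\det H)I$,
and the Ricci identity gives $\dv_gC=(K-c)\nabla\rho$. Hence
\begin{equation}\label{eq:div}
\dv_g(\mu^{-j}C)=\mu^{-j}\big(K-c-j\mu^{-2}\det H\big)\nabla\rho .
\end{equation}
If $\cD=0$, the case $j=1$ is the Codazzi equation for $H/\mu$, and $(ii)$
follows from Bonnet's theorem. A variation $v$ of $\rho$ produces
$\dot H=-cvI-\hess v$ and $\mu\dot\mu=(1-c\rho)v-g(\nabla\rho,\nabla v)$. By
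(\ref{eq:div}) with $j=3$, the operator $D_\rho\cD\,v$ differs from
$-\dv_g(\mu^{-3}C\nabla v)=-J^{-1}\dv(a^2(A+E)dv)$ by a term of order zero. Now
use the identity $\dv(a^2T\,dv)=a\dv(T\,d(av))-av\dv(T\,da)$ with $T=A+E$.\qed

\section{A family of rotation surfaces}

Consider pairs $(\beta,\phi)$, where $\phi$ is an even real analytic function
of $x\in[-1,1]$ with $\phi_x(1)=-\beta/2$, and the equations
\begin{equation}\label{eq:ode}\chi''+2\phi'\chi'=n^2q\chi .\end{equation}
The coefficients are analytic in $r=e^{-2t}\in[0,1]$, with
$\phi'=-2\beta r+O(r^2)$ and $q=1-4\beta r+O(r^2)$. For $n\geq2$, let $\chi_n$
be the Frobenius solution for which $e^{nt}\chi_n$ is analytic in $r$ and
equals $1$ at $r=0$. For $n=1$, the substitution $\chi=e^t\tilde\chi(r)$ gives
$$4r^2\tilde\chi_{rr}-4r\phi'\tilde\chi_r+(1+2\phi'-q)\tilde\chi=0.$$
This equation is nonsingular after division by $r^2$, so all its solutions are
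analytic on $[0,1]$.

Let $w$ and $\zeta$ be the even and the odd solution of (\ref{eq:ode}) for
$n=1$ with $w(0)=\zeta'(0)=1$. We call $(\beta,\phi)$ {\em admissible\/} if
$e^{-t}w$ and $e^{-t}\zeta'$ are positive on $0\leq r\leq1$. In an analytic
family of pairs this is an open condition, and $\tilde w$, $\tilde\zeta$ and
$e^{nt}\chi_n$ depend analytically on the parameters. For an admissible pair set
$$f_{\beta,\phi}=\frac1w(\cos\theta,\sin\theta,\zeta),\qquad
y=\frac{\zeta}{\zeta'}.$$
Notice that
\begin{equation}\label{eq:y} y'=1-qy^2+2\phi'y .\end{equation}

\begin{lemma}\label{le:rot} Let $(\beta,\phi)$ be admissible.

\noindent$(i)$ The map $f_{\beta,\phi}$ is an analytic embedding of $\Sf^2$
transversal to the position vector. For all small $c$, the pair $(g,\rho)$ that
it induces has $\<C,A\>>0$ and $E=0$.

\noindent$(ii)$ For $c=0$, the function $V$ in (\ref{eq:lin}), which we call
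the potential of $(\beta,\phi)$, is
\begin{equation}\label{eq:V}
V=\big((1-x^2)\phi_x\big)_x+(1-x^2)\phi_x^2-(q_xy+2qy_x).
\end{equation}
$(iii)$ For $n\geq2$, the smooth solutions of $(P-V)u=0$ of frequency $n$ on
$\{x>-1\}$ are the multiples of $\hat\chi_ne^{in\theta}$, where
$\hat\chi_n=e^\phi(\chi_n-n^{-2}y\chi_n')$. Moreover,
\begin{equation}\label{eq:match}
\hat\chi_n(0)=e^{\phi(0)}\chi_n(0),\qquad
\hat\chi_n'(0)=(1-n^{-2})e^{\phi(0)}\chi_n'(0).
\end{equation}
The smooth solutions of frequency $0$ are odd in $x$.
\end{lemma}

\proof $(i)$ In the coordinate $Z=e^{-t+i\theta}$ at the north pole, the map is
$(Z,\tilde\zeta(|Z|^2))/\tilde w(|Z|^2)$, with $\tilde w(0),\tilde\zeta(0)>0$.
Since $\zeta'>0$, it is analytic and its radial projection is a diffeomorphism
of $\Sf^2$. Put $\varrho=1/w$ and $z=\zeta/w$. The Wronskian identity shows
that $z'$ is a positive constant times $e^{-2\phi}\varrho^2$. Hence the
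Euclidean second fundamental form is positive definite at the poles, and
elsewhere it is a positive multiple of
\begin{equation}\label{eq:sff}
(\varrho'z''-\varrho''z')\,dt^2+\varrho z'\,d\theta^2
=\varrho z'\,(q\,dt^2+d\theta^2).
\end{equation}
The connections of the metrics $g_c$ are projectively equivalent, so the second
fundamental forms for different $c$ are proportional. Therefore $C$ is a
positive multiple of $A$.

$(ii)$ Translating the surface shows that its coordinate functions lie in the
kernel of $D_\rho\cD$. With $\gamma=a/w$ and $U=(1-x^2)V$, this means that
$\gamma''=(q+U)\gamma$ and $(\gamma\zeta)''=U\gamma\zeta$. Eliminating $U$
gives $\gamma'/\gamma=\phi'-qy$. Using (\ref{eq:y}) we get
$U=\phi''+\phi'^2-q'y-2qy'$, which is (\ref{eq:V}).

$(iii)$ By the above, $\gamma=e^{-\phi}/\zeta'$ up to a constant factor, which
we drop. The equation for $u=\gamma h(t)e^{in\theta}$ is
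$(\gamma^2h')'=(n^2-1)q\gamma^2h$. For
$h=\hat\chi_n/\gamma=e^{2\phi}(\zeta'\chi_n-n^{-2}\zeta\chi_n')$, equation
(\ref{eq:ode}) gives
$$\gamma^2h'=(1-n^{-2})\chi_n'/\zeta',\qquad
(\chi_n'/\zeta')'=n^2q\gamma^2h .$$
Thus $\hat\chi_ne^{in\theta}$ is a solution. As $y=1$ at $r=0$, it equals $Z^n$
times an analytic function of $|Z|^2$ that does not vanish at the pole. Any
independent solution is unbounded there. Formula (\ref{eq:match}) follows from
$y(0)=\phi'(0)=0$ and $y'(0)=1$. For frequency $0$, the bounded solutions are
the multiples of $\gamma\zeta$.\qed

We now make an explicit choice. Fix an even integer $k\geq4$ and let
\begin{equation}\label{eq:choice}
\beta=\frac{k+3}{k+1},\qquad \phi(0)=0,\qquad
\phi_x=-\frac{kx}{4(k+1)}-\frac{(k+6)x}{4(k+x^2)}.
\end{equation}
Then $\phi_x(1)=-\beta/2$, and $q=\beta(x^2-x_0^2)$ with $x_0=\sqrt{2/(k+3)}$.
Write $x_0=\tanh t_0$, and let $B=\{|x|\leq x_0\}$ be the band where $q\leq0$.
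For a function $h$ of $x$, put
$$[h]=\frac1{2\pi}\int_0^{2\pi}h(x_0\sin\alpha)\,d\alpha
=\frac{\sqrt\beta}{\pi}\int_{-x_0}^{x_0}\frac{h\,dx}{\sqrt{-q}}.$$

\begin{lemma}\label{le:choice} The pair (\ref{eq:choice}) is admissible,
$\chi_{k/2}'(0)=0$, and its potential $V_0$ has irrational mean $[V_0]$. As
$k\to\infty$, the maps $f_{\beta,\phi}$ converge in $C^\infty$ to an embedding
onto a convex rotation surface.
\end{lemma}

\proof Let $n=k/2$ and $\chi=(1-x^2)^{k/4}\exp\big(kx^2/(4k+4)\big)$. Then
$\chi'/\chi=-np$ with $p=x(k+x^2)/(k+1)$, and (\ref{eq:ode}) amounts to
$$-2\phi_xp=n\Big(\frac{1-p^2}{1-x^2}-\beta\Big)+p_x .$$
Both sides equal $x^2(2k^2+7k+6+kx^2)/(2(k+1)^2)$. Hence $\chi_n$ is a multiple
of the even function $\chi$.

The function $h=\chi^{1/n^2}$ satisfies $h''+2\phi'h'\leq qh$. Thus
$e^{2\phi}(w'h-wh')$ is nondecreasing as long as $w>0$, whence $w\geq h>0$ for
$t\geq0$. Since $h$ decays only like $e^{-t/n}$, we also get $\tilde w(0)>0$.
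On $[0,t_0]$ we have $-q\leq1$ and $\phi'\leq0$, so (\ref{eq:y}) gives
$y\leq\tan t$ as long as $\zeta'>0$. As $t_0<1$, it follows that $\zeta'>0$ on
$[0,t_0]$. Beyond $t_0$ the function $e^{2\phi}\zeta'$ increases. So $\zeta'>0$
everywhere, and $\tilde\zeta(0)>0$ because $\zeta$ does not tend to zero. This
proves admissibility.

The last term of (\ref{eq:V}) equals $2\sqrt{-q}\,(\sqrt{-q}\,y)_x$ on $B$, so
it has mean zero. By partial fractions, the sum of the first two terms is an
even polynomial with rational coefficients plus
$$\frac{k+6}{16}\left(\frac{17k+10}{k+x^2}
-\frac{k(k+1)(k+14)}{(k+x^2)^2}\right).$$
The polynomial has rational mean. The formula
$[(s+x^2)^{-1}]=(s(s+x_0^2))^{-1/2}$ and its derivative at $s=k$ show that
$[V_0]$ differs by a rational number from
$$-\frac{(k+6)(k^3-k-6)}{16(k+2)}\sqrt{\frac{k+3}{k(k+1)(k+2)}}\,.$$
This is irrational, since $k^3-k-6>0$ and
$k(k+1)(k+2)(k+3)=(k^2+3k+1)^2-1$ is not a square.

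Finally, (\ref{eq:choice}) is analytic in $1/k$ at $1/k=0$, where it becomes
$(1,-x^2/4)$. For that pair $q=x^2\geq0$, so $e^{2\phi}w'$ and
$e^{2\phi}\zeta'$ are nondecreasing for $t\geq0$. It is therefore admissible,
and its surface is convex by (\ref{eq:sff}).\qed

From now on $\beta$, $\phi$, $q$, $A$, $P$ and $B$ are those given by
(\ref{eq:choice}). The operator $P$ is diagonal in the basis of spherical
harmonics. Hence it is self-adjoint on $\cH=\{v\in L^2: Pv\in L^2\}$, and
smooth functions are dense for the norm $\|v\|_\cH=\|v\|_0+\|Pv\|_0$. Let
$L=P-V_0$, and let $\Pi$ be the orthogonal projection onto its kernel. Both
commute with $G$.

\begin{proposition}\label{prop:spec}
$(i)$ The kernel of $L$ is a finite dimensional space of smooth functions, and
$L+\Pi\colon\cH\to L^2$ is an isomorphism.

\noindent$(ii)$ There is $m\geq2$ with the following property. If
$\Gamma\subset G$ is generated by $R_{2\pi/m}$ and the two reflections, then
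the $\Gamma$-invariant part of $\ker L$ is spanned by
$u_*=\hat\chi_m\cos m\theta$.

\noindent$(iii)$ There is an even polynomial $\psi$ with $\psi_x(1)=0$ such
that the derivative $\dot V$ at $\tau=0$ of the potential $V_\tau$ of
$(\beta,\phi+\tau\psi)$ satisfies $\int_{\Sf^2}\dot Vu_*^2\neq0$.
\end{proposition}

\proof $(i)$ On functions of frequency $n$, the operator $L$ agrees with the
elliptic operator $\Delta+\beta n^2-V_0$. So it suffices to bound
$\|Lv\|_0/\|v\|_0$ from below on these functions, uniformly for large $|n|$.
Suppose instead that there are unit vectors $v$ of frequency $n$, along a
sequence $|n|\to\infty$, with $Lv\to0$. Then $Pv$ stays bounded.

The normalized spherical harmonics $e_\ell$ of frequency $n$ and degree
$\ell\geq|n|$ are eigenfunctions of $P$ with eigenvalues
$$\beta n^2-\ell(\ell+1)\in(k+1)^{-1}\Z ,$$
and consecutive eigenvalues differ by more than $2|n|$. Hence, up to a factor
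of modulus one, $v=e_\ell+O(1/|n|)$ in $L^2$ for some $\ell$ whose eigenvalue
stays bounded. Pairing $Lv$ with $e_\ell$ gives
\begin{equation}\label{eq:lim}
\beta n^2-\ell(\ell+1)-\<V_0e_\ell,e_\ell\>\to0 .
\end{equation}
We use the recurrence $xe_\ell=d_{\ell+1}e_{\ell+1}+d_\ell e_{\ell-1}$, where
$d_\ell=\sqrt{(\ell^2-n^2)/(4\ell^2-1)}$. Since $\ell^2/n^2\to\beta$, we have
$d_{\ell+j}\to x_0/2$ for each fixed $j\in\Z$. Therefore
$\<x^je_\ell,e_\ell\>\to[x^j]$ for all $j\geq0$, and
$\<V_0e_\ell,e_\ell\>\to[V_0]$ by polynomial approximation. Then
(\ref{eq:lim}) forces $[V_0]\in(k+1)^{-1}\Z$, contrary to Lemma \ref{le:choice}.

$(ii)$ By Lemma \ref{le:rot}-$(iii)$, the kernel contains a nonzero function of
frequency $n\geq2$ that is even in $x$ exactly when $\chi_n'(0)=0$, and it
contains no such function of frequency $0$. The set of these $n$ is finite by
$(i)$ and contains $k/2$. Let $m$ be its largest element.

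$(iii)$ Write $\chi=\chi_m$ and $\hat\chi=\hat\chi_m$. Differentiate
(\ref{eq:ode}) and $\hat\chi''=(m^2q+(1-x^2)V_\tau)\hat\chi$ at $\tau=0$.
Multiplying by $e^{2\phi}\chi$ and $\hat\chi$, respectively, and integrating
over $t\geq0$, we obtain
$$\chi(0)\,\partial_\tau\chi'(0)=2\int_0^1\psi_xe^{2\phi}\chi\chi'\,dx,\qquad
\hat\chi(0)\,\partial_\tau\hat\chi'(0)=-\int_0^1\dot V\hat\chi^2\,dx .$$
We may take for $\psi_x$ the product of $x(1-x^2)$ and any even polynomial.
Since $\chi\chi'\not\equiv0$, some choice makes the first integral nonzero. By
(\ref{eq:match}), the second is then nonzero as well.\qed

\section{Two linear problems}

We use the language of tame Fr\'echet spaces and smooth tame maps of
\cite{ha}, Part II. In this section all fields are smooth and complex valued,
and pointwise inner products are extended bilinearly.

We first show that $L+\Pi$ remains invertible under perturbations that do not
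change its principal part on $B$. Let $\kappa=(T,W)$ consist of a symmetric
contravariant $2$-tensor $T$ on $\Sf^2$ {\em vanishing on $B$\/} and a function
$W$. Set
$$\cK_\kappa v=\dv(T\,dv)+Wv,\qquad L_\kappa=L+\Pi+\cK_\kappa .$$

\begin{proposition}\label{prop:inv} If $|\kappa|_5$ is small enough, then
$L_\kappa$ is bijective on $C^\infty(\Sf^2)$. The map
$(\kappa,h)\mapsto L_\kappa^{-1}h$ is smooth tame, has complex linear
derivative, and commutes with $G$.
\end{proposition}

\proof Let $q_+=\max(q,0)$. We have $A(dv,d\bar v)\geq q|\nabla v|^2$ because
$q\leq1$. For $j\geq2$, integration by parts gives
$$\int q_+^{j+1}|\nabla v|^2\leq-\mbox{Re}\int q_+^j\bar v\,Pv
+\frac12\int P(q_+^j)\,|v|^2 .$$
The case $j=2$ yields $\|q_+^{3/2}\nabla v\|_0\lesssim\|v\|_\cH$. Now take
$j=5$, replace $v$ by $v_\theta$, and integrate the first term on the right by
parts in $\theta$. Since $|\partial_\theta|\leq1$, we get
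$$\|q_+^3v_{\theta\theta}\|_0^2\lesssim\|q_+^3v_{\theta\theta}\|_0\|Pv\|_0
+\|q_+^{3/2}\nabla v\|_0^2 ,$$
so $\|q_+^3v_{\theta\theta}\|_0\lesssim\|v\|_\cH$. As
$\Delta=P+\beta\partial_\theta^2$, these bounds imply
$\|\Delta(q_+^3v)\|_0\lesssim\|v\|_\cH$, and hence
$\|q_+^3\nabla^2v\|_0\lesssim\|v\|_\cH$. All derivatives of $T$ vanish on $B$,
so $|T|\lesssim|T|_3\,q_+^3$ and $|\nabla T|\lesssim|T|_3\,q_+^2$ by Taylor's
formula. Therefore
$$\|\cK_\kappa v\|_0\lesssim|\kappa|_3\|v\|_\cH .$$
By Proposition \ref{prop:spec}-$(i)$, the operator $L_\kappa\colon\cH\to L^2$
has a uniformly bounded inverse when $|\kappa|_3$ is small.

Let $h$ be smooth and $v=L_\kappa^{-1}h$. Rotations preserve the condition on
$T$. Thus $R_\vartheta^*v=L_{R_\vartheta^*\kappa}^{-1}R_\vartheta^*h$ is a
smooth function of $\vartheta$ with values in $\cH$, and differentiating the
equation gives
$$\|\partial_\theta^jv\|_\cH\lesssim\|h\|_j
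+\sum_{i=1}^j|\kappa|_{i+3}\|\partial_\theta^{j-i}v\|_\cH .$$
By induction and the interpolation inequalities,
\begin{equation}\label{eq:tang}
\|\partial_\theta^jv\|_\cH\lesssim\|h\|_j+|\kappa|_{j+3}\|h\|_0 .
\end{equation}

To recover the other derivatives, write the equation as
$$M_\kappa v=h+\beta v_{\theta\theta}+(V_0-1-\Pi)v,\qquad
M_\kappa=\Delta-1+\cK_\kappa .$$
For small $|\kappa|_3$ the operator $M_\kappa$ is elliptic, and it is an
isomorphism $H^{s+2}\to H^s$ for every $s\geq0$. Rotating this equation, we see
that if $\vartheta\mapsto R_\vartheta^*v$ is smooth into $H^s$, then it is
smooth into $H^{s+2}$. Hence $v$ is smooth. The elliptic estimate, with the
commutators bounded by interpolation, reads
$$\|v\|_{s+2}\lesssim\|M_\kappa v\|_s+(1+|\kappa|_{s+1})\|v\|_1 .$$
Expansion in spherical harmonics and Young's inequality give, for any
$\delta>0$,
$$\|v_{\theta\theta}\|_s+\|v\|_{s+1}\leq\delta\|v\|_{s+2}
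+C_{s,\delta}\big(\|\partial_\theta^{s+2}v\|_0+\|v\|_0\big).$$
Together with (\ref{eq:tang}), these yield first $\|v\|_2\lesssim\|h\|_2$, and
then
$$\|v\|_s\lesssim\|h\|_s+|\kappa|_{s+3}\|h\|_2,\qquad s\geq2 .$$
By this tame estimate and the identity
$L_{\tilde\kappa}^{-1}-L_\kappa^{-1}
=-L_{\tilde\kappa}^{-1}\cK_{\tilde\kappa-\kappa}L_\kappa^{-1}$,
the inverse is continuous and has derivative
$-L_\kappa^{-1}\cK_{\dot\kappa}L_\kappa^{-1}h$ with respect to $\kappa$.
Iterating, it is smooth tame. It commutes with $G$ by uniqueness.\qed

The second problem is the linearization of the condition that the asymptotic
curves stay fixed. We denote the Lie derivative by $\cL$. Vector fields on $B$
need not be tangent to its boundary.

\begin{proposition}\label{prop:gauge} There is a tame linear map, commuting
with $G$ and with complex conjugation, that assigns to each tensor $T=T^\perp$
on $B$ a vector field $Y$ on $B$ and a number $\lambda$ such that
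\begin{equation}\label{eq:gauge}
(\cL_YA)^\perp=T+\lambda\Theta^\perp .
\end{equation}
The number $\lambda$ is uniquely determined by (\ref{eq:gauge}).
\end{proposition}

\proof For $Y=\xi\partial_t+\eta\partial_\theta$, equation (\ref{eq:gauge}) is
the system
\begin{equation}\label{eq:sys}
\begin{aligned}
\eta'+q\xi_\theta&=F_1:=-(1-x^2)T^{t\theta},\\
q'\xi+2q(\xi'-\eta_\theta)&=F_2:=(1-x^2)(T^{\theta\theta}-qT^{tt}+\lambda).
\end{aligned}
\end{equation}
Map the torus with coordinates $(\alpha,\theta)$ onto $B$ by
$x=x_0\sin\alpha$, and put $\sigma=\sqrt\beta\,x_0\cos\alpha$. Then
$\sigma^2=-q$ and $\sigma\partial_t=\sqrt\beta\,(1-x^2)\partial_\alpha$. Split
a smooth function $\omega$ on the torus into its even and odd parts under
$\alpha\mapsto\pi-\alpha$. By Whitney's theorem on even functions, this writes
it uniquely as $\omega=\eta+\sigma\xi$ with $\eta$ and $\xi$ smooth on $B$.
Applying $\sigma\partial_t+q\partial_\theta$, we see that (\ref{eq:sys}) is
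equivalent to
\begin{equation}\label{eq:transport}
\sqrt\beta\,\omega_\alpha+\frac{q}{1-x^2}\,\omega_\theta
=\frac{\sigma F_1-F_2/2}{1-x^2}.
\end{equation}
Since $[q/(1-x^2)]=\sqrt\beta-\beta$, adding a periodic function of $\alpha$ to
$\theta$ turns the vector field on the left into
$\sqrt\beta\,(\partial_\alpha+(1-\sqrt\beta)\partial_\theta)$. The number
$\sqrt\beta$ is a quadratic irrational, because $(k+1)(k+3)=(k+2)^2-1$. Hence
$|j+(1-\sqrt\beta)n|^{-1}\lesssim1+|n|$ for all $(j,n)\in\Z^2\setminus\{0\}$.
Exactly one $\lambda$ makes the mean of the right side of (\ref{eq:transport})
vanish, and $|\lambda|\lesssim|T|_0$. For that $\lambda$, Fourier series give a
unique solution $\omega$ of mean zero, with a loss of one derivative in Sobolev
norms. The normalization says that $\eta$ has mean zero on the torus, so
uniqueness gives the assertions on $G$ and conjugation.

It remains to estimate $Y$ on $B$. Let $N_{i,j}$ be the supremum of the
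derivatives of $\xi$ and $\eta$ of order at most $i$ in $t$ and at most $j$ in
$\theta$. By the Sobolev inequality,
$N_{0,j}\lesssim|\omega|_{j+1}\lesssim|T|_{j+4}$. We claim that
$$N_{i,j}\lesssim|T|_{i+j}+N_{i-1,j+1},\qquad i\geq1 .$$
For $\eta$ this follows from the first equation in (\ref{eq:sys}). For $\xi$,
by symmetry we may work on $0\leq t\leq t_0$. Write $r=t-t_0$ and $q=rp^2$,
with $p$ smooth and positive, and put $\Xi=\int_{t_0}^t\eta_\theta\,dt$. The
second equation becomes
$$(1+2r\partial_r)\big(p\,(\xi-\Xi)\big)=(F_2-q'\Xi)/p .$$
A smooth solution of $(1+2r\partial_r)u=h$ satisfies
$u(r)=\int_0^1h(s^2r)\,ds$, so each derivative of $u$ is bounded by the
supremum of the same derivative of $h$. The derivatives of $\Xi$ that occur are
bounded by a multiple of $N_{i-1,j+1}$, and the claim follows. By induction,
$|Y|_j\lesssim|T|_{j+4}$ for all $j$.\qed

\section{Proof of Theorem \ref{thm:main}}

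We rely on Hamilton's implicit function theorem with quadratic error
(\cite{ha}, Part III, Theorem 3.3.1).

\begin{theorem}\label{thm:ham} Let $\mathcal X,\mathcal Y,\mathcal Z$ be tame
Fr\'echet spaces, let $\mathcal U\subset\mathcal X\times\mathcal Y$ be open,
and let $\cF\colon\mathcal U\to\mathcal Z$ be a smooth tame map with
$\cF(\mathbf x_0,\mathbf y_0)=0$. Suppose that there are smooth tame maps
$\mathcal V(\mathbf x,\mathbf y)h$, linear in $h\in\mathcal Z$, and
$Q(\mathbf x,\mathbf y)\{\tilde h,h\}$, bilinear in
$\tilde h,h\in\mathcal Z$, such that
$$D_{\mathbf x}\cF\;\mathcal Vh=h+Q\{\cF,h\}\quad\mbox{on }\mathcal U.$$
Then for every $\mathbf y$ near $\mathbf y_0$ there is $\mathbf x$ with
$(\mathbf x,\mathbf y)\in\mathcal U$ and $\cF(\mathbf x,\mathbf y)=0$.
\end{theorem}

Since $\mathcal U$ may be shrunk, $\mathbf x$ can be chosen to tend to
$\mathbf x_0$ as $\mathbf y\to\mathbf y_0$.

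We apply this in spaces of fields that are analytic in $\theta$. Decompose a
real tensor field on $\Sf^2$ or on $B$ as $u=\sum u_n$, with $u_n$ of frequency
$n$. Let $\cA$ be the space of such fields, of a given type, for which all the
norms
$$\|u\|_{\cA,s}=\Big(\sum_n\cosh(2n)\,\|u_n\|_s^2\Big)^{1/2}$$
are finite. The map $u\mapsto\sum\sqrt{\cosh2n}\;u_n$ identifies $\cA$, norm by
norm, with the space of smooth real fields, which is tame (\cite{ha}, Part II,
Section 1.3). So $\cA$ is tame. The subspaces defined by $\Gamma$-invariance or
by $T=T^\perp$ are tame direct summands, hence also tame.

\begin{lemma}\label{le:strip} Let $\cN$ be a smooth tame map between spaces of
smooth complex fields, defined on a ball of some Sobolev norm about a real
rotation invariant field. Suppose that it has complex linear derivative and
commutes with rotations and conjugation. Then $\cN$ restricts to a smooth tame
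map from the corresponding ball of $\cA$ into $\cA$. The same holds if $\cN$
has real parameters, or further unrestricted arguments in which it is linear.
\end{lemma}

\proof For $u\in\cA$, the field $u^\vartheta=\sum e^{in\vartheta}u_n$ is a
continuous function of $\vartheta$ in the strip $|\mbox{Im}\,\vartheta|\leq1$
with values in $C^\infty$, holomorphic in the interior. Moreover,
$\|u^\vartheta\|_s\leq\|u^i\|_s=\|u\|_{\cA,s}$. Thus $\cN(u^\vartheta)$ is a
holomorphic extension of $R_\vartheta^*\cN(u)$. Comparing components of each
frequency gives $\cN(u)\in\cA$ and $\cN(u)^i=\cN(u^i)$. Now $u\mapsto u^i$
embeds $\cA$ as a closed real subspace of the complex fields and preserves all
norms. So $\cN$ and its derivatives inherit their continuity and tame
estimates.\qed

Let ``$\ext$'' denote Seeley's extension operator \cite{se} in the variable
$x$, followed by a cutoff. We apply it to the components of fields in the
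coordinates $(x,\theta)$. It extends fields on $B$ to fields on $\Sf^2$ that
vanish near the poles, is bounded in every $C^s$ norm, and can be chosen to
commute with $G$. Lemma \ref{le:strip} applies to $\ext$, to restriction to
$B$, to $\Pi$, and to the maps in Propositions \ref{prop:inv} and
\ref{prop:gauge}. It also applies to differential operators that commute with
rotations and are analytic in the jets. All maps below are built from these,
and all unknowns and right-hand sides are $\Gamma$-invariant elements of $\cA$.

\medskip\noindent{\em The equations.} For small $c$, $\tau$ and $b$, the pair
$(\beta+b,\ \phi+\tau\psi-bx^2/4)$ is admissible. Let $(\bar g,\bar\rho)$ be
the metric and the function induced by its rotation surface in the model of
$\Q_c^3$. They are $G$-invariant, and analytic jointly in the point and the
parameters. Let $z=(v,X,b)$ be small, where $v$ is a function on $\Sf^2$ and
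$X$ is a vector field on $B$. Define a diffeomorphism of $\Sf^2$ by
$\Psi(x,\theta)=(x,\theta)+\ext X$, and set
$$g=\Psi^*\bar g,\qquad\rho=\bar\rho\circ\Psi+v,\qquad
\cG(c,\tau,z)=(\cG_1,\cG_2)=\big(\cD(g,\rho),\,E(g,\rho)|_B\big).$$
Here $E$ is defined by (\ref{eq:E}) with the fixed tensor $A$. As $\bar g$ and
$\bar\rho$ are analytic and independent of $\theta$, the pair $(g,\rho)$ is
analytic in the $1$-jet of $(v,\ext X)$, and its formation commutes with $G$.
Hence $\cG$ is smooth tame. By Lemmas \ref{le:darboux} and \ref{le:rot}, we
have $\cG_1=0$ whenever $v=0$, and $\cG(c,\tau,0)=0$.

\medskip\noindent{\em An inverse up to two obstructions.} Fix $(c,\tau,z)$ near
the origin. Given a function $u$ on $\Sf^2$ and a vector field $Y$ on $B$, vary
$X$ by the field with components $\dot X^j=Y^j+Y(X^j)$. The resulting variation
of $\Psi$ is $d\Psi(\hat Y)$ for a vector field $\hat Y$ on $\Sf^2$ that
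extends $Y$. Vary $v$ by $\dot v=u/a+\hat Y(v)$. Then
$\dot g=\cL_{\hat Y}g$ and $\dot\rho=\hat Y(\rho)+u/a$. The formation of $\cD$
and $C$ commutes with diffeomorphisms, and $A+E$ is a multiple of $C$.
Therefore
\begin{equation}\label{eq:var}
\begin{aligned}
\dot\cG_1&=D_\rho\cD\,(u/a)+\hat Y(\cG_1),\\
\dot\cG_2&=D_\rho E\,(u/a)|_B+(\cL_YA)^\perp+(\cL_Y\cG_2)^\perp+\nu\cG_2,
\end{aligned}
\end{equation}
where $\nu=-\<\cL_Y(A+E),A\>/\<A,A\>$.

Given $h=(h_1,h_2)$, we choose $u$ and $Y$ as follows. The first entry of
$\kappa=(E-\ext\cG_2,\ V_0-V)$ vanishes on $B$, and $\kappa=0$ at the origin.
So we may define $u$ and the number $\lambda_1(h)$ by
$$u=L_\kappa^{-1}(-Jh_1/a),\qquad \Pi u=\lambda_1(h)\,u_* ,$$
using Propositions \ref{prop:inv} and \ref{prop:spec}-$(ii)$. Let $Y$ and
$\lambda_2(h)$ be given by Proposition \ref{prop:gauge} for
$T=h_2-D_\rho E\,(u/a)|_B$. Write $\cR h=(\dot v,\dot X)$ for the corresponding
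variation. Then (\ref{eq:lin}) and (\ref{eq:var}) give
\begin{equation}\label{eq:approx}
D_{(v,X)}\cG\;\cR h=h+\big(\lambda_1(h)J^{-1}au_*,\ \lambda_2(h)\Theta^\perp\big)
+Q\{\cG,h\},
\end{equation}
where
$$Q\{\tilde h,h\}=\Big(\hat Y(\tilde h_1)
-J^{-1}a\dv\big((\ext\tilde h_2)\,du\big),\
(\cL_Y\tilde h_2)^\perp+\nu\tilde h_2\Big).$$
The maps $\cR$, $\Lambda=(\lambda_1,\lambda_2)$ and $Q$ are smooth tame in all
their arguments, including $(c,\tau,z)$.

\medskip\noindent{\em Bifurcation.} To remove the solutions $z=0$, consider
$$\cF(\tau,z;c,\epsilon)=\epsilon^{-1}\cG(c,\tau,\epsilon z)
=\int_0^1D_z\cG(c,\tau,s\epsilon z)\,z\,ds .$$
By the second expression, this map is smooth tame also at $\epsilon=0$. For the
pair $(\bar g,\bar\rho)$, the tensor $C$ is a multiple of $A-b\Theta$. Hence at
$c=\epsilon=0$ we have
\begin{equation}\label{eq:F0}
\cF=\Big(-J^{-1}a\,(P-V_\tau)(av),\ \
D_\rho E\,v|_B+(\cL_XA)^\perp-b\,\Theta^\perp\Big),
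\end{equation}
with coefficients evaluated on the surface of $(\beta,\phi+\tau\psi)$. For
$\tau=0$ put $v_*=u_*/a$. Proposition \ref{prop:gauge} provides $X_*$ and $b_*$
such that $z_*=(v_*,X_*,b_*)$ satisfies $\cF(0,z_*;0,0)=0$.

Evaluate $\cR$, $\Lambda$ and $Q$ at $(c,\tau,\epsilon z)$. We claim that
$\Lambda(\partial_\tau\cF)$ and $\Lambda(\partial_b\cF)$ form a basis of $\R^2$
at $(0,z_*;0,0)$. There $\kappa=0$ and $\partial_b\cF=(0,-\Theta^\perp)$, so
$\Lambda(\partial_b\cF)=(0,1)$. For $h=\partial_\tau\cF$, equation
(\ref{eq:F0}) and $Lu_*=0$ give
$$(L+\Pi)u=L\big((\partial_\tau a)v_*\big)-\dot Vu_* .$$
Thus $\Pi u=-\Pi(\dot Vu_*)$, which is nonzero by Proposition
\ref{prop:spec}-$(iii)$. So $\lambda_1(\partial_\tau\cF)\neq0$, proving the
claim.

Consequently, near that point each $h$ determines unique numbers $\dot\tau$ and
$\dot b$, linear in $h$ and smooth tame, such that
$h^\sharp=h-\dot\tau\,\partial_\tau\cF-\dot b\,\partial_b\cF$ satisfies
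$\Lambda(h^\sharp)=0$. Set $\mathcal Vh=(\dot\tau,\cR h^\sharp,\dot b)$. Since
$D_{(v,X)}\cF$ equals $D_{(v,X)}\cG$ at $(c,\tau,\epsilon z)$, equation
(\ref{eq:approx}) yields
$$D_{(\tau,z)}\cF\;\mathcal Vh=h+\epsilon\,Q\{\cF,h^\sharp\}.$$
By Theorem \ref{thm:ham}, for all small $(c,\epsilon)$ the equation $\cF=0$ has
a solution $(\tau,z)$, which tends to $(0,z_*)$ as $(c,\epsilon)\to0$.

\medskip\noindent{\em The embedding.} Take such a solution with
$\epsilon\neq0$, and let $\bar g,\bar\rho,\Psi,g,\rho$ correspond to
$(c,\tau,\epsilon z)$. Then
$$\hat\rho=\rho\circ\Psi^{-1}=\bar\rho+\epsilon\,v\circ\Psi^{-1}$$
is $\Gamma$-invariant and satisfies $\cD(\bar g,\hat\rho)=0$. Lemma
\ref{le:darboux}-$(ii)$ gives an isometric immersion $f$ of the rotation
invariant analytic metric $\bar g$ into $\Q_c^3$, with $\Gamma$-invariant shape
operator $S$. As $(c,\epsilon)\to0$, its fundamental forms converge in
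$C^\infty$ to those of $f_{\beta,\phi}$. After a congruence, $f$ therefore
converges to $f_{\beta,\phi}$ in the model. In particular, $f$ is an embedding
for small $(c,\epsilon)$.

Let $\bar S$ be the tensor $H/\mu$ of $(\bar g,\bar\rho)$, which is rotation
invariant. Then $S=\bar S+\epsilon(\dot S+o(1))$, where $\dot S$ is the
derivative of $H/\mu$ in the direction $v_*$ at the pair induced by
$f_{\beta,\phi}$. If $\dot S$ vanished identically, then $\hess v_*$ would be a
linear expression in $v_*$ and $dv_*$ with smooth coefficients. Both vanish at
the poles because $m\geq2$, so integration along meridians would give $v_*=0$.
Hence $\dot S\neq0$. It is real and has only the frequencies $\pm m$. Thus the
component of $S$ of frequency $m$ is nonzero for small $(c,\epsilon)$.

Now $f\circ R_\vartheta$ is congruent to $f$ if and only if
$R_\vartheta^*S=\pm S$. The minus sign is impossible, since $\tr S>0$ at the
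poles. The plus sign forces $e^{im\vartheta}=1$, and for such $\vartheta$ it
does occur, by $\Gamma$-invariance.

\medskip\noindent{\em Analyticity.} It suffices to show that $\hat\rho$ is
analytic, for then both fundamental forms of $f$ are. It is a smooth solution
of the analytic equation $\cD(\bar g,\cdot)=0$. Near the poles $H$ is definite,
so the equation is elliptic and $\hat\rho$ is analytic \cite{mo}.

Fix $x_1\in(-1,1)$. Since $\ext X$ and $\rho$ belong to $\cA$, the closed curve
$\Psi(x_1,\cdot)$ is analytic, and so are $\hat\rho$ and $d\hat\rho$ along it.
For the pair $(g,\rho)$ we have $H_{\theta\theta}>0$ away from the poles, by
(\ref{eq:sff}) and closeness to $f_{\beta,\phi}$. Hence the curve is
noncharacteristic. The Cauchy--Kovalevskaya theorem gives an analytic solution
$\rho_1$ near the curve with the same Cauchy data as $\hat\rho$.

Both $\rho$ and $\rho_1\circ\Psi$ solve
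$$H_{xx}H_{\theta\theta}-H_{x\theta}^2=(K-c)\mu^2\det(g_{ij})$$
for the metric $g$. These functions and the coefficients are smooth in $x$ near
$x_1$, with values in the bounded holomorphic functions on some strip
$|\mbox{Im}\,\theta|<2\delta$. Subtracting, we find that
$h=\rho-\rho_1\circ\Psi$ solves a linear second order equation, in which the
coefficient of $h_{xx}$ on $x=x_1$ is $-H_{\theta\theta}\neq0$. After shrinking
the strip and the interval, $U=(h,h_x,h_\theta)$ therefore satisfies
$$U_x=M_1U_\theta+M_2U,\qquad U(x_1,\cdot)=0,$$
with matrices $M_1$ and $M_2$ that are bounded and holomorphic in $\theta$.
Iterate the integrated equation $j$ times, each time using Cauchy's estimate
with a loss $\delta/j$ of width. For real $\theta$ this gives
$$|U(x,\theta)|\leq\frac{(C_0\,j\,|x-x_1|)^j}{j!}\,\sup|U|,$$
with $C_0$ independent of $j$. Letting $j\to\infty$ shows that $h=0$ near
$x=x_1$. So $\hat\rho=\rho_1$ near the curve, and $\hat\rho$ is analytic
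everywhere.

This proves the first assertion of the theorem for all $c$ near $0$, and hence
for all $c$ by scaling. For the second, take $c=0$ and, for each even
$k\geq4$, choose $\epsilon$ so small that $|f-f_{\beta,\phi}|_k<1/k$. Then
apply the last assertion of Lemma \ref{le:choice}.\qed

\section{Proofs of Corollaries \ref{cor:range} and \ref{cor:warp}}

\noindent{\em Proof of Corollary \ref{cor:range}.} The positive cases are
Theorem 1 and Remarks 7-$(i)$ of \cite{mt}, and Theorem \ref{thm:main} rules
out $n=2$. For $n=3$ and $c>0$, a classical example suffices, namely a covering
of Cartan's minimal isoparametric hypersurface. View $\Sf^4$ as the unit sphere
of the traceless symmetric $3\times3$ matrices. Let
$D=\mbox{diag}(1,0,-1)/\sqrt2$, and define $f\colon SO(3)\to\Sf^4$ by
$f(\gamma)=\gamma D\gamma^{-1}$. The induced metric is left invariant, and the
standard basis $E_{12},E_{23},E_{13}$ of the Lie algebra is orthogonal with
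squared lengths $1,1,4$. Hence right translation by $\gamma_s=\exp(sE_{13})$
belongs to $Iso^0(SO(3))$. Suppose it were induced by an isometry of $\Sf^4$.
Since $f(\gamma)=f(I)$ for all diagonal $\gamma\in SO(3)$, we would have
$f(\gamma\gamma_s)=f(\gamma_s)$ for all of them. Then
$\gamma_sD\gamma_s^{-1}$ would be diagonal, which is false for
$0<s<\pi/2$.\qed

\noindent{\em Proof of Corollary \ref{cor:warp}.} Take the embedding $f$
constructed above with $c=0$. The rotations $R_\vartheta$ act with
cohomogeneity one, and the complement of the poles is a warped product of an
interval and a circle. The curvature changes sign, so the metric is not
homogeneous and $Iso^0$ consists of the $R_\vartheta$ only. If $f(\Sf^2)$ were
a rotation surface, the rotations about its axis would induce this whole group.
Then every $f\circ R_\vartheta$ would be congruent to $f$, contrary to Theorem
\ref{thm:main}.\qed

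\begin{thebibliography}{99}
\bibitem{ars} H. Alencar, H. Rosenberg and G. Silva Neto, {\em A spectral
criterion for the local rigidity of nonconvex spheres of revolution and Euler's
rigidity problem}, arXiv:2612.38092 (2026).
\bibitem{ba} D. Bambusi, {\em Lyapunov center theorem for some nonlinear PDE's:
a simple proof}, Ann. Scuola Norm. Sup. Pisa 29 (2000), 823--837.
\bibitem{cv} S. Cohn-Vossen, {\em Unstarre geschlossene Fl\"achen}, Math. Ann.
102 (1930), 10--29.
\bibitem{co} R. Connelly, {\em A counterexample to the rigidity conjecture for
polyhedra}, Publ. Math. IH\'ES 47 (1977), 333--338.
\bibitem{cr} M. Crandall and P. Rabinowitz, {\em Bifurcation from simple
eigenvalues}, J. Funct. Anal. 8 (1971), 321--340.
\bibitem{gqrz} M. Ghomi, H. Qiu, M. Raffaelli and Y. Zhang, {\em Nonrigidity of
smooth tight surfaces}, arXiv:2611.17269 (2026).
\bibitem{ha} R. S. Hamilton, {\em The inverse function theorem of Nash and
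Moser}, Bull. Amer. Math. Soc. 7 (1982), 65--222.
\bibitem{hu} Hu, preprint, reference 31 of \cite{ars}, described there in
Sections 1 and 1.2.
\bibitem{mo} C. B. Morrey, {\em On the analyticity of the solutions of analytic
non-linear elliptic systems of partial differential equations, I}, Amer. J.
Math. 80 (1958), 198--218.
\bibitem{mt} I. Moutinho and R. Tojeiro, {\em Polar actions on compact
Euclidean hypersurfaces}, arXiv:0704.1807 (2007).
\bibitem{pt} P. Plotnikov and J. Toland, {\em Nash--Moser theory for standing
water waves}, Arch. Ration. Mech. Anal. 159 (2001), 1--83.
\bibitem{po} A. V. Pogorelov, {\em Extrinsic geometry of convex surfaces},
Amer. Math. Soc., 1973.
\bibitem{re} E. Rembs, {\em Zur Verbiegung von Fl\"achen im Grossen}, Math. Z.
56 (1952), 271--279.
\bibitem{sab} I. Kh. Sabitov, {\em Infinitesimal sliding bendings of compact
surfaces and Euler's conjecture}, Sibirsk. Mat. Zh. 64 (2023), 1065--1082.
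\bibitem{sa} R. Sacksteder, {\em The rigidity of hypersurfaces}, J. Math. Mech.
11 (1962), 929--939.
\bibitem{se} R. T. Seeley, {\em Extension of $C^\infty$ functions defined in a
half space}, Proc. Amer. Math. Soc. 15 (1964), 625--626.
\bibitem{ya} S.-T. Yau, {\em Problem section}, in: Seminar on Differential
Geometry, Ann. of Math. Stud. 102, Princeton, 1982, 669--706.
\end{thebibliography}
\end{document}
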